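\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\A}{\mathbf A}\newcommand{\C}{\mathbf C}\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}\newcommand{\T}{\mathbf T}\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}\newcommand{\p}{\mathfrak p}
\newcommand{\Qlbar}{\overline{\Q}_l}\newcommand{\rbar}{\overline r}
\newcommand{\rhobar}{\overline\rho}\newcommand{\tu}{\tilde u}
\newcommand{\wt}{\widetilde}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\WD}{WD}

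\title[Integral monodromy over CM fields]{Integral monodromy for automorphic Galois representations over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_2$ over a CM field, of any weight. We prove that for all but finitely many primes $l$, the monodromy operators of its $l$-adic Galois representations are the expected ones and do not degenerate modulo $l$. The same holds for $\GL_n$ where the residual representation is irreducible. Under further hypotheses we determine the exact power of $l$ dividing the monodromy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}
Fix a CM field $F$ and a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n(\A_F)$. For every $\iota:\Qlbar\cong\C$ there is a Galois representation $r_\iota(\pi)$ \cite{HLTT,Sch}. It is compatible with the local Langlands correspondence up to semisimplification, by Varma \cite{Var} away from $l$ and by A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW} at $l$; see \cite{Hev} for torsion classes. The monodromy operator is harder to control, because $r_\iota(\pi)$ is in general obtained only as an $l$-adic limit. Allen and Newton \cite{AN}, building on an idea of Luu \cite{Luu}, identified it for $n=2$, weight $0$ and a density one set of primes $l$. Yang \cite{Yang} treated ordinary $\pi$ in rank two. Matsumoto \cite{Mat} treated all weights in rank two for a positive density set of primes, and many cases in higher rank.

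These theorems say that certain $l$-adic matrices are non-zero, but not how divisible they are by $l$. For an elliptic curve with multiplicative reduction at $v$, the monodromy is the valuation of the minimal discriminant, so it survives modulo almost every $l$. We prove that the same is true for $\pi$, although no motive is known to be attached to it.

\begin{theorem}\label{thm:A}
Let $F$ be a CM field and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$, of any weight. For all but finitely many primes $l$, every $\iota:\Qlbar\cong\C$ and every finite place $v\nmid l$, we have
\[\iota\WD(r_\iota(\pi)|_{G_{F_v}})^{\mathrm{F\text{-}ss}}\cong\rec_{F_v}(\pi_v\lvert\det\rvert^{-1/2}),\]
and the Artin conductor at $v$ of the residual representation $\rbar_\iota(\pi)$ equals the conductor of $\pi_v$.
\end{theorem}

This is deduced from a result in arbitrary rank. Let $t_v$ generate a Sylow pro-$l$ subgroup of the inertia group $I_v$.

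\begin{theorem}\label{thm:B}
Let $F$ be CM or totally real and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\A_F)$. For all but finitely many $l$, every $\iota$ such that $\rbar_\iota(\pi)$ is irreducible, and every $v\nmid l$:
\begin{enumerate}
\item $\iota\WD(r_\iota(\pi)|_{G_{F_v}})^{\mathrm{F\text{-}ss}}\cong\rec_{F_v}(\pi_v\lvert\det\rvert^{(1-n)/2})$;
\item $\rbar_\iota(\pi)(t_v)-1$ has the same Jordan type as the monodromy operator of $\rec_{F_v}(\pi_v)$, and $\rbar_\iota(\pi)$ has the same conductor as $\pi$ at $v$.
\end{enumerate}
If $n=2$, or if $\pi$ has a supercuspidal component, the irreducibility hypothesis can be omitted.
\end{theorem}

When the monodromy does vanish modulo $l$, we can say exactly how far. Let $\cO$ be a ring of $l$-adic integers, with maximal ideal $\lambda$, over which $r_\iota(\pi)$ is defined. We say that $\pi$ \emph{occurs modulo $\lambda^m$ at level $K$} if its Hecke eigenvalues define a homomorphism to $\cO/\lambda^m$ from the Hecke algebra of the mod $\lambda^m$ cohomology of level $K$ and the weight of $\pi$ (see \S\ref{ss:coh}).

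\begin{theorem}\label{thm:C}
Suppose that $(\pi,\iota)$ is admissible in the sense of Definition~\ref{def:adm}, and that $\pi_v$ is ramified. Let $K$ be Iwahori at the ramified places of $\pi$ other than $v$, and maximal elsewhere. For every $m\ge1$, the representation $r_\iota(\pi)\bmod\lambda^m$ is unramified at $v$ if and only if $\pi$ occurs modulo $\lambda^m$ at level $K$. There are only finitely many such $m$.
\end{theorem}

Thus for $n=2$ the matrix $r_\iota(\pi)(t_v)$ is conjugate over $\cO$ to $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, where $x$ generates the modulus of the deepest level lowering congruence. Admissibility can be arranged by solvable base change for almost all $\lambda$ at which $\rbar_\iota(\pi)$ is irreducible. We do not prove Theorem~\ref{thm:C} for small $l$ or over an imaginary quadratic field itself, and we do not remove irreducibility from Theorem~\ref{thm:B} in general.

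\subsection*{Method of proof}
In \cite{AN} the level is lowered over an extension of $F$ supplied by potential automorphy. That extension depends on $l$, so different primes cannot be compared. We work over a fixed field, where the cohomology of lower level is finitely generated. We therefore need an analogue modulo $\lambda^m$ of the theorem of Mazur and Ribet \cite{Rib} (compare \cite{Dum} over $\Q$), and it must allow torsion classes \cite{CV}.

We twist $\rbar=\rbar_\iota(\pi)$ by a mod $l$ character whose weights violate purity, and add the conjugate dual. Degree shifting \cite{ACC} shows that the resulting $\rhobar$ comes from a cusp form on $U(n,n)$. We change the level of this form by the method of Khare--Wintenberger \cite{KW}, and then return to $\GL_n$. There are two difficulties.

First, $\rhobar$ is reducible, and Taylor--Wiles primes cannot kill the off-diagonal dual Selmer groups. We choose them so that the corresponding relations become generic bilinear equations (Proposition~\ref{prop:pres}). We use the generalized matrix algebras of \cite{BC}; the role of cup products in such relations is familiar from \cite{WWE}.

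Second, we must show that the boundary cohomology at the new level is large. If it were not, the patched cohomology of the Shimura variety would be Cohen--Macaulay at a generic point of the reducible locus. The Galois action, analysed as in \cite{BLR,Nek}, splits it into many consecutive twists by a line bundle, and these are too many to be all Cohen--Macaulay (Proposition~\ref{prop:support}). The model for this is the failure of the Cohen--Macaulay property for modules of covariants of a torus \cite{Sta}.

\subsection*{Notation}
CM fields are imaginary, with maximal totally real subfield $F^+$ and a fixed complex conjugation $c\in G_{F^+}$. We assume $n\geq2$ and put $f=[F^+:\Q]$. The cyclotomic character is $\epsilon$. Our conventions for weights, Hecke operators and Hodge--Tate weights are those of \cite[\S2]{ACC}. We write $\xi$ for the weight of $\pi$, put $H_\tau=\{\xi_{\tau,i}+n-i\}_{i}$, and let $D=\max_\tau(\max H_\tau-\min H_\tau)$.

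We write $r=r_\iota(\pi):G_F\to\GL_n(\cO)$, $\lambda=(\varpi)$ and $k=\cO/\lambda$. We enlarge $\cO$ freely, keeping the ideal $\lambda^m$ fixed. Irreducible means absolutely irreducible. RACSDC means regular algebraic, conjugate self-dual and cuspidal. The Galois representation $\rho_\Pi$ of an RACSDC $\Pi$ is polarized with odd sign and satisfies full local--global compatibility (see \cite[\S2.1]{BLGGT}).

\section{Congruences and twists}

The \emph{type} of a nilpotent or unipotent matrix is the partition given by its Jordan blocks. Types are ordered by dominance. The type of a representation of $\GL_n(F_v)$, or of a local Galois or Weil--Deligne representation in characteristic zero, is that of its monodromy operator. Let $K_v(\nu)$ be the standard parahoric subgroup whose block sizes form the partition dual to $\nu$.

\begin{lemma}\label{lem:local}
Let $v\nmid l$ and let $\sigma$ be a generic irreducible representation of $\GL_n(F_v)$.
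\begin{enumerate}
\item If $\sigma$ has an Iwahori-fixed vector, then $\sigma^{K_v(\nu)}\neq0$ if and only if $\sigma$ has type $\le\nu$.
\item A Frobenius semisimple Weil--Deligne representation with the same semisimplification as $\rec(\sigma)$ has type at most that of $\sigma$. If the types are equal, it is isomorphic to $\rec(\sigma)$.
\item The lifting ring of a representation $G_{F_v}\to\GL_n(k)$ is reduced and $\cO$-flat of pure dimension $n^2+1$. A unipotently ramified lift of type $\le\nu$ lies on a component all of whose $\Qlbar$-points are unipotently ramified of type $\le\nu$. A lift corresponding to a generic representation lies on only one component.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) see \cite[\S2]{Mat}. For (2), the monodromy of $\rec(\sigma)$ lies in the open orbit in the space of possible monodromy operators $N$, and orbits are determined by the ranks of the powers of $N$ between isotypic parts. For (3) see \cite[\S2]{Sho} and \cite[\S1.3]{BLGGT}.
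\end{proof}

A mod $l$ representation is \emph{decomposed generic} if there is a prime $p\neq l$, totally split in $F$, such that at each place above $p$ it is unramified with Frobenius eigenvalues satisfying $\alpha_i\neq p\alpha_j$ for $i\ne j$.

\begin{defn}\label{def:adm}
The pair $(\pi,\iota)$ is admissible if the following hold.
\begin{enumerate}
\item $f$ is even and $f>n^2$. Each rational prime that ramifies in $F$, or lies below a ramified place of $\pi$, splits in an imaginary quadratic subfield of $F$.
\item If $\pi_v$ is ramified, then it has an Iwahori-fixed vector, and $q_v-1$ has a divisor greater than $n$ and prime to $l$.
\item $l>2(n+1)(D+1)$, and $F$ and $\pi$ are unramified above $l$.
\item $\rbar$ is irreducible and decomposed generic.
\end{enumerate}
\end{defn}

We assume admissibility up to and including the proof of Theorem~\ref{thm:converse}. Let $\Sigma$ be the set of places of $F^+$ below the ramified places of $\pi$. By \cite{Var}, $r$ is unipotently ramified above $\Sigma$ and unramified at the other places prime to $l$. By \cite[Theorem 1.2.1, Corollary 1.2.2]{AHTW}, it is crystalline above $l$ with weights $H_\tau$. We will use the following elementary fact.
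\begin{equation}\label{eq:digits}
\text{If }\textstyle\sum_{i<j}a_il^i\equiv0\bmod(l^j-1)\text{ and all }|a_i|<l-1,\text{ then all }a_i=0.
\end{equation}

For example, $\rbar|_{G_{F(\zeta_l)}}$ is irreducible. Otherwise $\rbar\cong\rbar\otimes\psi$ for a non-trivial character $\psi$ of $\Gal(F(\zeta_l)/F)$, and $\psi^n=1$. By Fontaine--Laffaille theory, $\psi$ is given on inertia above $l$ by a product of fundamental characters with exponents of size at most $D$. Then \eqref{eq:digits} makes $\psi$ unramified, which is absurd.

\subsection{Cohomology}\label{ss:coh}
Let $K=\prod K_v$ be parahoric above $\Sigma$ and maximal elsewhere. Let $X_K$ be the locally symmetric space of $\GL_n/F$, and let $V_\xi$ be the local system of weight $\xi$ over $\cO$. Here and for the unitary groups below, stabilizers have order prime to $l$, and we treat the spaces as orbifolds.

A place of $F$ is \emph{good} if it has degree one over $\Q$ and its residue characteristic is different from $l$, unramified in $F$, and not below $\Sigma$. Let $\T$ be the $\cO$-algebra generated by the Hecke operators $T_{w,i}$, $T_{w,n}^{-1}$ at good places, and let $\theta_\pi:\T\to\cO$ give the eigenvalues of $\pi$. Then $\pi$ \emph{occurs modulo $\lambda^m$ at level $K$} if $\theta_\pi\bmod\lambda^m$ vanishes on the annihilator of $H^*(X_K,V_\xi/\lambda^m)$.

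Let $E\cong\Z^{f-1}$ be the group of squares of units of $F^+$. It acts trivially on $V_\xi$, by the purity of $\xi$. Dividing by the centre at infinity gives a fibration $X_K\to\overline X_K$ with fibre $(E\otimes\mathbf R)/E$ and base of dimension $(n^2-1)f$. Since $[\cO_F^\times:E^n]$ is prime to $l$, classes pulled back by the determinant span the cohomology of the fibre. The Leray--Hirsch theorem gives a Hecke equivariant isomorphism
\begin{equation}\label{eq:LH}
H^*(X_K,V_\xi/\lambda^m)\cong H^*(\overline X_K,V_\xi/\lambda^m)\otimes\textstyle\bigwedge^*\Hom(E,\cO).
\end{equation}

\subsection{Twisting}
Let $\Omega$ be a non-empty proper subset of $\Hom(F^+,\Qlbar)$. For $\tau:F\to\Qlbar$ define $a_\tau\in\Z$ by
\[\min H_\tau+a_\tau=n\ \text{ if }\tau|_{F^+}\in\Omega,\qquad\max H_\tau+a_\tau=n-1\ \text{ otherwise}.\]
Put $\wt H_\tau=(H_\tau+a_\tau)\sqcup(2n-1-H_{\tau c}-a_{\tau c})$. This set lies in an interval of length $2D+1$. Its first part consists of its $n$ largest elements if $\tau|_{F^+}\in\Omega$, and of its $n$ smallest otherwise. Note that $a_\tau+a_{\tau c}$ is not constant. For a character $\chi:G_F\to k^\times$ we put
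\[\rbar_1=\rbar\otimes\chi,\qquad\rbar_2=\rbar_1^{c,\vee}\otimes\epsilon^{1-2n},\qquad\rhobar=\rbar_1\oplus\rbar_2.\]

\begin{lemma}\label{lem:chi}
Let $T=T^c$ be a finite set of good places. There are a character $\chi$, a finite set $S\supsetneq\Sigma$ of places of $F^+$, and places $\tu\mid u$ for $u\in S$, with the following properties.
\begin{enumerate}
\item Above $l$, $\chi$ is the reduction of a crystalline character with weights $a_\tau$.
\item Away from $l$, $\chi$ is ramified only at the $\tu$, where it is tame of order greater than $n$ on inertia. For $u\notin\Sigma$, the place $\tu$ is good and not in $T$.
\item $\rhobar$ is decomposed generic. For $w\in T$, the matrices $\rbar_1(\Frob_w)$ and $\rbar_2(\Frob_w)$ have no common eigenvalue.
\item For a prime $s$, which may be taken arbitrarily large, there is an element $\gamma\in G_{F(\zeta_l)}\cap\ker r$ of pro-$s$ order with $\rhobar(\gamma)=\diag(\zeta,\zeta^{-1})$, where the scalar $\zeta$ has order $s$.
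\end{enumerate}
The places $\tu$ and the characters $\chi|_{I_{\tu}}$, for $u\in\Sigma$, may be fixed in advance.
\end{lemma}
\begin{proof}
Let $T_1$ consist of $T$ and the places above $l$, $\Sigma$ and a large decomposed generic prime for $\rbar$. Choose local characters on $T_1$ satisfying (1)--(3). Let $U$ be the group of $T_1$-units. By Chevalley's congruence subgroup theorem \cite{Che}, the product of these characters on $U$ factors through $\prod k(\tu)^\times$ for a non-empty finite set of further places $\tu$. These are subject only to Chebotarev conditions in a fixed field $F(\zeta_j,U^{1/j})$. As $\overline{\mathbf F}_l^\times$ is divisible, we obtain a global character with the chosen components on $T_1$ and at most tame ramification at the $\tu$.

For large $s$ we may also require each $\tu$ to split in the field obtained by adjoining to $F(\zeta_s)$ the $s$th roots of all elements whose valuations outside $T_1$ are divisible by $s$. By class field theory there is then a character of order $s$ which is ramified exactly at $\tu$ and trivial on $T_1$. Multiplying by such characters, we arrange that $s$ divides the order of $\chi|_{I_{\tu}}$. For $\gamma$ take the pro-$s$ part of a suitable element of $I_{\tu}I_{\tu^c}$.
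\end{proof}

\begin{lemma}\label{lem:irred}
Let $\rho:G_F\to\GL_{2n}(\Qlbar)$ be unramified almost everywhere and crystalline with weights $\wt H_\tau$, with semisimplified reduction $\rhobar$. Then $\rho$ is irreducible.
\end{lemma}
\begin{proof}
Otherwise a constituent lifts $\rbar_1$. By Fontaine--Laffaille theory it has weights $H_\tau+a_\tau$. The weights of its determinant at $\tau$ and $\tau c$ then have a sum that depends on $\tau$. This is impossible for an algebraic character.
\end{proof}

\subsection{Taylor--Wiles primes}\label{ss:TW}
Let $L_N$ be the extension of $F(\zeta_{l^N})$ cut out by $\rhobar$. A faithful module of dimension at most $l-2$ for a finite group with no normal $l$-subgroup is semisimple \cite[Theorem A]{Gur}. Since $l\ge n^2+2n+4$, adding $\rhobar\oplus\overline\epsilon$ to an extension of $k$ by $Y$ shows that
\begin{equation}\label{eq:H1}
H^1(\Gal(L_1/F),Y)=0\quad\text{whenever }\dim Y\le n^2.
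\end{equation}
As $H^0(F,\ad\rbar(1))=0$, it follows that $H^1(\Gal(L_N/F),\ad\rbar(1))=0$.

A \emph{Taylor--Wiles pair} $(\sigma,\alpha)$ consists of an element $\sigma\in G_{F(\zeta_l)}$ of order prime to $l$, such that $\rbar_1(\sigma)$ and $\rbar_2(\sigma)$ have no common eigenvalue, and an eigenvalue $\alpha$ of $\rbar_1(\sigma)$. The eigenprojectors $e_{\sigma,\alpha}$ span $M_n(k)$. Indeed, $\rbar(G_{F(\zeta_l)})$ is adequate \cite[Appendix]{Tho}, and multiplication by a power of $\gamma$ separates the two blocks.

A \emph{Taylor--Wiles prime} of level $N$ is a good place $\tu$, not above $S$, together with a pair $(\sigma,\alpha)$ such that $\Frob_{\tu}=\sigma$ on $L_N$. We call it \emph{central} if the pair is $(\gamma,\zeta)$. Sets $Q$ of such primes are taken to avoid $T$ and to have distinct residue characteristics, not below $S$. We write $\Delta_Q=\prod_Q k(\tu)^\times/l^N$. By the vanishing above and the Chebotarev theorem, for every non-zero $\kappa\in H^1(F,\ad\rbar(1))$ there are Taylor--Wiles primes of any level with $\tr(e_{\sigma,\alpha}\kappa(\Frob_{\tu}))\neq0$. If $\kappa$ is scalar valued, they may be taken central.

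A \emph{twisting set} is a set $Q$ of central primes such that the group of classes in $F^\times/F^{\times l}$ with all valuations divisible by $l$ injects into $\Delta_Q/l$. Such sets exist, with size independent of $N$. If $N$ is large in terms of $m$, Poitou--Tate duality provides a lift $\chi_m:G_F\to(\cO/\lambda^m)^\times$ of $\chi$ with any prescribed restriction to the inertia groups outside $Q$. We require $\chi_m$ to satisfy Lemma~\ref{lem:chi}(1), and to agree with the Teichm\"uller lift $[\chi]$ on inertia away from $l$ and $Q$.

Let $\omega$ be the character of $\widehat\cO_F^\times$ given by $\prod\tau^{a_\tau}$ above $l$ and by $[\chi]$ above $S$, normalized to be trivial modulo $\lambda$ on $\cO_F^\times$. It has infinite order on $E$, because $a_\tau+a_{\tau c}$ is not constant. Let $\mathcal L$ be the local system on $X_K$ given by $\omega\circ\det$. An $\cO[\Delta_Q]$-module $Y$ also gives a local system, through the determinant. For $Y=\cO/\lambda^m$ with the action given by $\chi_m$, twisting identifies
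\begin{equation}\label{eq:twist}
H^*(X_K,V_\xi\otimes\mathcal L\otimes Y)\cong H^*(X_K,V_\xi/\lambda^m),
\end{equation}
and multiplies $T_{w,i}$ by $\chi_m(\Frob_w)^i$.

\section{Boundary cohomology}

\subsection{The unitary group}\label{ss:unitary}
Let $G=U(n,n)$ over $F^+$, with Siegel parabolic $P=MU$ and $M=\mathrm{Res}_{F/F^+}\GL_n$. Its Shimura varieties have dimension $d=n^2f$. Define a level $\wt K$ which is hyperspecial outside $S$. At $u\in S$ it is the parahoric subgroup of $\GL_{2n}(F_{\tu})$ inside the Siegel parahoric which meets $M$ in $K_{\tu}\times K_{\tu^c}$. Let $\wt V$ be the algebraic local system with Hodge--Tate weights $\wt H_\tau$, twisted by the character of $\wt K_S$ extending $\omega\circ\det$. A generic representation contains this character at $u$ exactly when it is induced from the twist by $[\chi]$ of a generic representation of $M(F^+_u)$ with $K_{\tu}\times K_{\tu^c}$-fixed vectors.

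Let $\wt\T$ be the Hecke algebra of $G$ at the good places outside $S$ and $Q$, and let $\m$ be the maximal ideal attached to $\rhobar$. The Satake map $\wt\T\to\T$ corresponds to $\varrho\mapsto\varrho\oplus\varrho^{c,\vee}\epsilon^{1-2n}$ on Galois representations.

For a set $Q$ of Taylor--Wiles primes, let $\wt K_0(Q)$ be parahoric of type $(n_u,2n-n_u)$ at $\tu\in Q$, where $n_u$ is the multiplicity of $\alpha$. Let $\wt K_1(Q)$ be the kernel of the map $\wt K_0(Q)\to\Delta_Q$ given by the determinants of the blocks of size $n_u$. We localize at $\m$, and at the eigenvalues of the positive Hecke operators at $Q$ that assign $\alpha$ to these blocks. The compactly supported, ordinary and boundary cohomology of $\wt V$ at level $\wt K_1(Q)$ then give an exact triangle of minimal perfect $\cO[\Delta_Q]$-complexes
\[C_{c,Q}\to C_Q\to C_{\partial,Q}.\]
We use the following known facts.
\begin{enumerate}
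\item[(a)] Taking coinvariants for the factor of $\Delta_Q$ at $\tu$ gives the triangle for $Q\smallsetminus\{\tu\}$. For an RACSDC representation contributing to $C_Q$, the group $I_{\tu}$ acts by the diamond character on the summand lifting the $\alpha$-eigenspace, and trivially on its complement. These are local statements \cite[\S5]{Tho}, \cite{MT}.
\item[(b)] $C_Q$ lies in degrees $\geq d$ and $C_{c,Q}$ lies in degrees $\le d$, because $F^+\ne\Q$ and $\rhobar$ is decomposed generic of length two \cite[Theorem 1.1]{CS}.
\item[(c)] A discrete cohomological automorphic representation of $G$, unramified at the non-split places, has an isobaric base change to $\GL_{2n}/F$, compatibly at the finite places. Every RACSDC representation unramified at the non-split places arises in this way, and contributes to cohomology. The same holds for the totally definite form of $G$ which is quasi-split at all finite places \cite[\S5]{Lab}, \cite{Shin}.
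\end{enumerate}

\begin{lemma}\label{lem:boundary}
Let $Y$ be a finite $\cO[\Delta_Q]$-module.
\begin{enumerate}
\item If all primes in $Q$ are central, then $H^*(C_{\partial,Q}\otimes Y)$ is, as a $\wt\T$-module, the sum of two copies of $H^*(X_K,V_\xi\otimes\mathcal L\otimes Y)_{\rbar_1}$, with degrees raised by $n^2|\Omega|$ and by $n^2(f-|\Omega|)$.
\item For any $Q$ and any $\varepsilon\in E$, the module $H^*(C_{\partial,Q}\otimes Y)$ is killed by a product of elements $\omega(\varepsilon)^{n}a-1$ with $a\in\Delta_Q$. The product is independent of $Y$, and the number of factors is bounded in terms of $|Q|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only the Siegel stratum contributes. Any other would give $\rhobar$ at least three constituents, by the existence of Galois representations for torsion classes; see the proof of \cite[Theorem 2.4.2]{ACC}. The Siegel stratum is a disjoint union, indexed by double cosets at $S\cup Q$, of torus bundles over spaces for $\GL_n$. Filter $\wt V$ by the weights of the centre of $M$. We obtain a spectral sequence whose terms are cohomology groups of $\GL_n$ with coefficients in the central weight spaces of $\bigwedge^*(\mathrm{Lie}\,U)^\vee\otimes\wt V$. The algebra $\wt\T$ acts through the Satake map \cite[\S\S3--4]{NT}. An eigensystem that survives localization at $\m$ is therefore that of $\rbar_1$ or $\rbar_2$. In each case the determinant of the Galois representation prescribes the central character modulo $\lambda$.

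At $u\in S$, the central character on $\cO_{F_{\tu}}^\times$ is $\chi^j$, where $0\le j\le n$ counts the coordinates of the first block which the double coset leaves in the first block. By Lemma~\ref{lem:chi}(2), $j=n$ for $\rbar_1$ and $j=0$ for $\rbar_2$. Each condition determines the double coset at $S$.

Above $l$, normalize the exponent of $\tau$ in the central character as a sum of Hodge--Tate weights. It lies between the sum of the $n$ smallest and the sum of the $n$ largest elements of $\wt H_\tau$. The two extremes occur only on the $U$-invariants of $\wt V_\tau$, in degree $0$, and on its coinvariants, in degree $n^2$. The exponents of $\det\rbar_1$ and $\det\rbar_2$ are extreme for every $\tau$, and the range has length less than $l-1$. By \eqref{eq:digits}, only one term survives for each double coset.

For $Q=\emptyset$ the term for $\rbar_1$ is the first one in (1). The term for $\rbar_2$ is carried to the second by $g\mapsto{}^tg^{-c}$ and a twist by a power of the norm. For general $Q$, the unit $\varepsilon$ acts trivially on the cohomology of each term, and by a scalar $(\omega(\varepsilon)^na)^{\pm1}$ on its coefficients. This proves (2).

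Finally let $Q$ be central. The Bruhat filtration by double cosets at $Q$ is stable under the positive Hecke operators. On the two extreme cosets at $\tu$ the level for $\GL_n$ is maximal, and these operators act through the Hecke algebra of $M$, with the two blocks in either order. So one extreme coset survives localization for $\rbar_1$, and the other for $\rbar_2$. For $Y=k$ these terms already account for the whole dimension, by (a). The other terms therefore vanish for $Y=k$, and hence for all $Y$.
\end{proof}

As $\omega|_E$ has infinite order, $C_{\partial,Q}[1/l]$ is acyclic. By (b), $H^d(C_Q)$ is torsion-free and is the only cohomology group of positive rank. It is rationally interior. By (c) and Lemma~\ref{lem:irred}, $\wt\T$ acts semisimply on $H^d(C_Q)[1/l]$, through RACSDC representations.

Let $J\subset\cO[\Delta_Q]$ be an ideal. By (b), $H^{d+1}(C_Q\otimes J)$ injects into $H^{d+1}(C_{\partial,Q}\otimes J)$. So if $\delta$ kills the latter group, then
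\begin{equation}\label{eq:lift}
\delta\cdot H^d(C_Q/J)\ \text{ lies in the image of }\ H^d(C_Q).
\end{equation}

\begin{prop}\label{prop:cusp}
Suppose that $0<n^2(f-|\Omega|)-j<f$. Let $Q$ be a twisting set whose level is large in terms of $m$. Then every $t\in\wt\T$ that kills $H^d(C_Q)$ also kills $H^j(\overline X_K,V_\xi/\lambda^m)_{\rbar}$, on which it acts by the Satake map twisted by $\chi_m$.
\end{prop}
\begin{proof}
The group $E/l^N$ is a direct summand of $\Delta_Q$. So we can lift the character of $\Delta_Q$ given by $\chi_m$ to an action on $Y=\cO/\lambda^{2m}$ in such a way that its product with $\omega$ is $1+\varpi^m\omega_1$ on $E$, with $\omega_1\in\Hom(E,\cO)$ primitive. By Lemma~\ref{lem:boundary}(1), \eqref{eq:lift} holds for some $\delta$ acting on $Y$ as a unit times $\varpi^m$. Thus $\varpi^mt$ kills $H^d(C_Q\otimes Y)$. This group is a submodule of the free $\cO/\lambda^{2m}$-module $C_Q^d\otimes Y$, so $t$ kills its image in $H^d(C_Q\otimes Y/\lambda^m)$. It also surjects onto $H^d(C_{\partial,Q}\otimes Y)$, by (b). Hence $t$ kills the image of
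\[H^d(C_{\partial,Q}\otimes Y)\to H^d(C_{\partial,Q}\otimes Y/\lambda^m),\]
which is the kernel of the Bockstein map $\beta$.

Use \eqref{eq:twist} and \eqref{eq:LH} on the first summand in Lemma~\ref{lem:boundary}(1). Then $\beta=\beta_0+\omega_1\wedge$, where $\beta_0$ is the Bockstein map for $V_\xi$ on $\overline X_K$. In particular $\beta^2=0$. Put $i=n^2(f-|\Omega|)-j$, and choose $\mu\in\bigwedge^{i-1}\Hom(E,\cO)$ with $\omega_1\wedge\mu$ primitive. The map $x\mapsto\beta(x\otimes\mu)$ is a Hecke equivariant embedding of $H^j(\overline X_K,V_\xi/\lambda^m)_{\rbar}$ in the kernel of $\beta$ in degree $d$.
\end{proof}

\section{Deformation rings}\label{sec:def}
In this section and the next, $|\Omega|=f/2$. We put $h=nf/2$.

\subsection{Rigid lifts}
Let $*$ be the anti-involution $g\mapsto\epsilon(g)^{1-2n}cg^{-1}c$ of $\cO[[G_F]]$, and let $\Psi=\left(\begin{smallmatrix}0&1_n\\1_n&0\end{smallmatrix}\right)$. Call $\rho$ \emph{polarized} if $\rho(g^*)=\Psi\,{}^t\!\rho(g)\Psi$. We choose bases making $\rhobar$ polarized. Then $G_{F^+}$ acts on $\ad\rhobar$, with $c$ acting by $X\mapsto-\Psi\,{}^t\!X\Psi$, and
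\[\ad\rhobar=W\oplus\ad_0\oplus W^\vee,\qquad W=\Hom(\rbar_2,\rbar_1),\quad\ad_0=\mathrm{Ind}_{G_F}^{G_{F^+}}\ad\rbar.\]

As in \cite[\S1.8]{BC}, lift the matrix units $E_{ij}$ of the first block to matrix units $e_{ij}\in\cO[[G_F]]$ with $\sum e_{ii}$ orthogonal to $\sum e_{ii}^*$. A polarized lift is \emph{rigid} if $\rho(e_{ij})=E_{ij}$. Every polarized lift is strictly equivalent to a rigid one, unique up to conjugation by matrices $\diag(t,t^{-1})$. Let $R_Q$ represent the rigid lifts which are Fontaine--Laffaille above $l$, unramified outside $S$, $Q$ and $l$, and of the shape described in \S\ref{ss:unitary}(a) at $Q$. It is an $\cO[\Delta_Q]$-algebra, and its tangent space is the usual Selmer group in $H^1(F^+,\ad\rhobar)$.

Conjugation by $\diag(t,t^{-1})$ makes $R_Q$ a complete graded ring. The entries of the upper, diagonal and lower blocks have degrees $1$, $0$ and $-1$. The degree zero part $R_{Q,0}$ is generated by the entries of the diagonal blocks and the products of an upper entry with a lower entry. By rigidity these are traces of elements of $\cO[[G_F]]$. So $R_{Q,0}$ is topologically generated by traces.

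A polarized representation over $\Qlbar$ with semisimplified reduction $\rhobar$ has a self-dual lattice \cite[Lemma 2.1.5]{CHT}. An irreducible submodule of its reduction is isotropic, so conjugating by $\diag(t,t^{-1})$, with $t$ of small valuation, makes the reduction split. Hence each $\rho_\Pi$ contributing to $H^d(C_Q)$ gives a point of $R_Q$, and $R_{Q,0}$ surjects onto the image of $\wt\T$ in $\End H^d(C_Q)$. Conversely, every $\Qlbar$-point of $R_{Q,0}$ comes from a lift. Indeed, it extends to the finitely generated algebra $\bigoplus_iR_{Q,i}$, of which $R_{Q,0}$ is a direct summand, and after rescaling the extension is continuous.

At $u\in S$, inertia separates $\rbar_1$ from $\rbar_2$. So $W$ and $W^\vee$ have no local cohomology there, and every lift is conjugate to a block diagonal one. Let $R_S$ be the completed tensor product of the lifting rings of the $\rbar_i|_{G_{F_{\tu}}}$, for $i=1,2$ and $u\in S$. It has dimension $1+2n^2|S|$. Adding frames at $S$ which make the lift block diagonal gives a graded $R_S$-algebra $R_Q^\square=R_Q[[X]]$, where $X$ denotes $2n^2|S|$ variables of degree zero.

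The Fontaine--Laffaille condition is formally smooth, also at non-split places \cite[\S3.2]{LTXZZ}. In the Greenberg--Wiles formula, the places above $l$ contribute $n(n-1)f$ for $\ad_0$, and $n^2f/2$ for each of $W$ and $W^\vee$. The real places contribute $-n^2f$ and $-n(n-1)f/2$ respectively. Let $e_Q$, $e$ and $e'$ be the dimensions of the dual Selmer groups for $\ad_0$, $W$ and $W^\vee$, with no condition at $S$. The Selmer and dual Selmer groups for $W$ and $W^\vee$ do not depend on $Q$. We find that $R_Q^\square$ is minimally generated over $R_S$ by
\begin{equation}\label{eq:gens}
1-2h+|Q|+e_Q,\qquad h+e,\qquad h+e'
\end{equation}
elements of degrees $0$, $1$ and $-1$ respectively.

\begin{lemma}\label{lem:alg}
Let $\Lambda$ be a complete Noetherian local domain. Let $b$, $b'$ be columns of $h+e$ and $h+e'$ variables, of degrees $1$ and $-1$. Let $Z$, $Z'$ be matrices of variables of degree zero, of sizes $e\times(h+e)$ and $e'\times(h+e')$. Let $x$ denote further variables of degree zero, and let $p$ be the total number of variables of degree zero. Then
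\[\Lambda[[x,Z,Z',b,b']]/(Zb,Z'b')\]
is a domain, and its degree zero part has dimension $\dim\Lambda+p+2h-1$.
\end{lemma}
\begin{proof}
Over a field, the scheme $Zb=0$ is a vector bundle over the locus $b\neq0$, while $b=0$ has codimension $h+e>e$ in the ambient space. So it is a geometrically integral complete intersection, and the corresponding scheme over $\Z$ is flat. The same holds for $Z'b'=0$. Thus the polynomial version of the ring is a domain, flat over $\Lambda$ of relative dimension $p+2h$. Its degree zero part has relative dimension one less. Both are graded by total degree, so these properties pass to the completions.
\end{proof}

\begin{lemma}\label{lem:dim}
For each minimal prime $\p$ of $R_S$, we have $\dim R^\square_{\emptyset,0}/(\p,X)\geq1$.
\end{lemma}
\begin{proof}
The obstruction theory of \cite[Lemma 2.2.11]{CHT} embeds the dual of the space of minimal relations over $R_S$ in the dual of the dual Selmer group. The embedding commutes with conjugation by $\diag(t,t^{-1})$. So there are at most $e_\emptyset$, $e$ and $e'$ relations of degrees $0$, $1$ and $-1$, and no others. Those of degree $\pm1$ have the form $Z_0b$ and $Z_0'b'$, with matrices $Z_0$, $Z'_0$ of degree zero. Hence $R_\emptyset^\square/\p$ is the quotient of the ring of Lemma~\ref{lem:alg}, with $\Lambda=R_S/\p$, by the entries of $Z-Z_0$ and $Z'-Z_0'$ and by $e_\emptyset$ further elements of degree zero. By \eqref{eq:gens}, its degree zero part has dimension at least $\dim R_S$.
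\end{proof}

\begin{prop}\label{prop:pres}
There is an integer $q$, and for each $N$ a set $Q_N$ of $q$ Taylor--Wiles primes of level $N$, with the following properties.
\begin{enumerate}
\item There is a graded surjection of $R_S$-algebras
\[R_\infty=R_S[[x,Z,Z',b,b']]/(Zb,Z'b')\to R_{Q_N}^\square,\]
where $R_\infty$ has $1-2h+q$ variables of degree zero.
\item $Q_N$ contains a twisting set. It also contains $2h$ disjoint subsets, for each of which the projectors $e_{\sigma,\alpha}$ span $M_n(k)$.
\end{enumerate}
\end{prop}
\begin{proof}
By \S\ref{ss:TW}, a bounded number of primes ensures (2) and $e_Q=0$. We add further primes to obtain the relations.

\emph{Step 1: commutators.} Choose cocycles $x_j$ and $y_i$ giving bases of the Selmer group for $W$ and of its dual in $H^1(F^+,W^\vee(1))$. Choose $x_j'$ and $y_i'$ likewise for $W^\vee$. For $g,g'\in G_{L_1}$ define elements of $\End(\rbar_1)$ by
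\[\phi_{ij}(g,g')=x_j(g)y_i(g')-x_j(g')y_i(g),\quad\phi'_{ij}(g,g')=y'_i(g)x'_j(g')-y'_i(g')x'_j(g).\]
We claim that these bilinear forms are linearly independent.

By \eqref{eq:H1}, each of the four families of cocycles stays independent on $G_{L_1}$. The $k$-span of the joint image of $G_{L_1}$ splits under $\gamma$ as $\mathcal G^+\oplus\mathcal G^-$. The maps $x_j$, $y_i'$ factor through $\mathcal G^+$, and $y_i$, $x_j'$ factor through $\mathcal G^-$. A linear relation would give
\[\textstyle\sum c_{ij}x_j(g)y_i(g')+\sum c'_{ij}y'_i(g)x'_j(g')=0\qquad(g\in\mathcal G^+,\ g'\in\mathcal G^-).\]
View the $y_i$ and the $x'_j$ as independent $G_F$-maps from $\mathcal G^-\otimes\rbar_1$ to $\rbar_2(1)$ and to $\rbar_2$. These targets are irreducible and not isomorphic, so the maps are jointly surjective. Hence $\sum_jc_{ij}x_j=0$ and $\sum_ic'_{ij}y'_i=0$, which proves the claim.

Since the projectors span $M_n(k)$, we can choose pairs $(\sigma_a,\alpha_a)$, with projectors $e_a$, and elements $g_a,g_a'\in G_{L_1}$, such that the vectors
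\begin{equation}\label{eq:basis}
\bigl(\tr e_a\phi_{ij}(g_a,g'_a),\ \tr e_a\phi'_{ij}(g_a,g'_a)\bigr)_{i,j}
\end{equation}
form a basis of $k^{e(h+e)+e'(h+e')}$. Let $\kappa_a$ be the commutator of $g_a$ and $g'_a$.

\emph{Step 2: the primes.} Let $\mathcal P=W\oplus\ad_0^{h+e}$, with the action
\[g(w,(X_j))=\bigl(gw+\textstyle\sum_j[x_j(g),gX_j],\ (gX_j)\bigr).\]
The obstruction to lifting $y_i$ to a class $\tilde y_i\in H^1(F^+,\mathcal P^\vee(1))$ lies in $H^2(F^+,\ad_0^\vee(1))^{h+e}$. It vanishes locally, by Tate duality, because $H^0(F_v^+,\ad_0)$ preserves the local condition on $W$. It then vanishes globally, by Poitou--Tate duality and \eqref{eq:H1}. Choose such lifts, and their analogues for $W^\vee$. Let $S'$ be a finite set containing $S$, the places above $l$, and all places where these lifts ramify.

Choose $\tu_a\notin S'$ with Frobenius $\sigma_a\kappa_a$ in a finite Galois extension containing $L_N$ and the fields cut out by all the classes above and by $H^1(G_{F,S'},\ad\rbar(1))$. This is a Taylor--Wiles prime for $(\sigma_a,\alpha_a)$. Every class in the last group is trivial at $\tu_a$, since $\kappa_a$ is a commutator and $\sigma_a$ has order prime to $l$. By Poitou--Tate duality there is a class
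\[\psi_a\in H^1(F,\ad\rbar)=H^1(F^+,\ad_0)\]
which is trivial on $S'$, unramified outside $\tu_a$, and satisfies $\psi_a(t_{\tu_a})=e_a$. Add the $\tu_a$ to our set of primes, and call the result $Q=Q_N$.

\emph{Step 3: the relations.} Let $\Lambda=k[(z_a)_a]/(z)^2$. The block diagonal lift $\rho_1=(1+\sum z_a\psi_a)\rhobar$, made rigid, gives a surjection $R_{Q,0}\to\Lambda$. Let $b_j\in R_{Q,1}$ be generators dual to the $x_j$, and put $B=R_{Q,1}\otimes_{R_{Q,0}}\Lambda$. Over the quotient $\Lambda\oplus B$ of $R_Q$, the universal lift has the form
\[(1+\textstyle\sum_jx_jb_j+v)\rho_1,\]
where the cochain $v$ has values in $W\otimes\m_\Lambda B$. Let $\mu:\m_\Lambda B\to k$ be a linear form, and put $\psi^{(j)}=\sum_a\mu(z_ab_j)\psi_a$. Expanding the condition that the lift is a homomorphism shows that
\[\Theta=\bigl(\mu(v)-\textstyle\sum_j[\psi^{(j)},x_j],\ (\psi^{(j)})_j\bigr)\]
is a cocycle with values in $\mathcal P$.

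We apply global reciprocity to $\Theta\cup\tilde y_i$. At a place of $S'$, conjugation makes $\rho_1$ constant. So the class of $\Theta$ comes from the local condition on $W$, and it pairs trivially with $\tilde y_i$. At any other place except the $\tu_a$, both classes are unramified. At $\tu_a$ the pairing is $\langle\Theta(t_{\tu_a}),\tilde y_i(\kappa_a)\rangle$, up to a non-zero constant which we absorb in $z_a$. Now $\tilde y_i(\kappa_a)=(g_a-1)\tilde y_i(g_a')-(g_a'-1)\tilde y_i(g_a)$, so this pairing is $\pm\sum_j\mu(z_ab_j)\tr e_a\phi_{ij}(g_a,g_a')$. As $\mu$ was arbitrary,
\[\textstyle\sum_j\overline Z_{ij}b_j=0\ \text{ in }B,\qquad\text{where }\overline Z_{ij}=\sum_a\tr\bigl(e_a\phi_{ij}(g_a,g_a')\bigr)z_a.\]
By the definition of $B$, these relations lift to relations $\sum_jZ_{ij}b_j=0$ in $R_Q$, with $Z_{ij}\in R_{Q,0}$ mapping to $\overline Z_{ij}$. The same argument gives relations $Z'b'=0$.

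By \eqref{eq:basis}, the entries of $Z$ and $Z'$ map to a basis of $\m_\Lambda$. As the $\psi_a$ are trivial on $S$, the map to $\Lambda$ extends to $R_Q^\square/\m_{R_S}$. These entries are therefore part of a minimal set of generators over $R_S$, and (1) follows from \eqref{eq:gens}.
\end{proof}

\section{Patching}
Put $A_\infty=R_{\infty,0}$ and $S_\infty=\cO[[y_1,\dots,y_q,X]]$, where the $1+y_i$ correspond to generators of $\Delta_{Q_N}$. By Lemma~\ref{lem:alg}, the minimal primes of $A_\infty$ are generated by those of $R_S$, and $A_\infty$ has pure dimension $\dim S_\infty$.

For each place $w$ above $S$, fix a partition $\nu_w$ and a component of the lifting ring of $\rbar|_{G_{F_w}}$ whose points are unipotently ramified of type $\le\nu_w$. Away from $\Sigma$ we take $\nu_w=(1^n)$. After twisting by $[\chi]$, these components define a minimal prime $\p$ of $R_S$. Let $K=K(\nu)$ be the corresponding parahoric level.

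\begin{prop}\label{prop:exist}
Some RACSDC representation contributing to $H^d(C_\emptyset)$ has local Galois representations at $S$ which lie on $V(\p)$ and on no other component.
\end{prop}
\begin{proof}
First take Iwahori level above $\Sigma$. Then $\pi$ contributes to the cohomology of $\overline X_K$ in the middle degree $j=(n^2-1)f/2$. Proposition~\ref{prop:cusp} gives $H^d(C_Q)\neq0$ for a twisting set $Q$. Comparing Euler characteristics, we get $H^d(C_\emptyset)\neq0$ at this level. So $\rhobar$ comes from an RACSDC representation.

Choose a solvable CM extension $F'/F$, linearly disjoint from $L_1$, in which the places above $l$ split. We require that at each place $w$ above $S$ the representation $\rbar$ be trivial, $q_w\equiv1\bmod l$, and the ramification index be a power of $l$. Inertia still separates the blocks, so \S\ref{sec:def} applies over $F'$. By base change and \S\ref{ss:unitary}(c), $\rhobar|_{G_{F'}}$ occurs on the definite unitary group at Iwahori level, with the character given by $[\chi]$.

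We use Taylor's Ihara avoidance \cite{Tay} over $F'$. Let $R_S^1$ be the quotient of the local ring on which inertia acts unipotently on each block, up to the twist by $[\chi]$. Let $R_S^\dagger$ be the quotient on which it acts on each block with $n$ fixed distinct characters of $l$-power order, up to the same twist. By \cite[\S3]{Tay}, both are equidimensional of dimension $\dim R_S$ and they agree modulo $\lambda$. The spectrum of $R_S^\dagger$ is irreducible. Each generic point of the special fibre of $R_S^1$ lies on a unique component, and every component contains such a point. By Lemma~\ref{lem:alg}, the corresponding quotients $A_\infty^1$ and $A_\infty^\dagger$ have the same properties.

Patching along the sets $Q_N$ gives modules over $A^1_\infty$ and $A^\dagger_\infty$ which are finite free over $S_\infty$, non-zero, and isomorphic modulo $\lambda$. Their supports are unions of components. The second has full support, by irreducibility. Comparing modulo $\lambda$, so does the first. Therefore the unipotent quotient $R'$ of $R_{\emptyset,0}$ over $F'$ is finite over $\cO$, and all its $\Qlbar$-points are automorphic.

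Restriction of traces makes $R=R^\square_{\emptyset,0}/(\p,X)$, formed over $F$, into an $R'$-algebra. In any domain quotient of $R/\m_{R'}R$, some power of each element of $G_F$ has characteristic polynomial over $k$. So all traces are algebraic over $k$, and the quotient is $k$. Thus $R$ is finite over $\cO$. By Lemma~\ref{lem:dim} it has a $\Qlbar$-point, and this comes from a lift $\rho$. The restriction $\rho|_{G_{F'}}$ is automorphic, and irreducible by Lemma~\ref{lem:irred}. So $\rho=\rho_\Pi$ by solvable descent \cite[Lemma 2.2.2]{BLGGT}. Lemma~\ref{lem:local} and \S\ref{ss:unitary}(c) show that $\Pi$ has the stated properties.
\end{proof}

\subsection{The patched Shimura variety}
Fix a non-principal ultrafilter on the integers $N$. By \S\ref{ss:unitary}(a), the complexes at level $Q_N$ have bounded ranks. Adjoin the variables $X$ and take ultraproducts modulo open ideals. We get a triangle $C_{c,\infty}\to C_\infty\to C_{\partial,\infty}$ of perfect $S_\infty$-complexes. Sequences of Hecke operators act on it through a finite commutative $S_\infty$-algebra $\T_\infty$. The module $M_\infty=H^d(C_\infty)$ is torsion-free over $S_\infty$, because $C_\infty$ starts in degree $d$.

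The elements in Lemma~\ref{lem:boundary}(2), for a fixed $\varepsilon$ with $\omega(\varepsilon)$ of infinite order, define some $\delta\in S_\infty$ with non-zero augmentation. Suppose that a sequence of Hecke and Galois operators kills each $H^d(C_{Q_N})$. By \eqref{eq:lift} it kills $\delta M_\infty$, and hence $M_\infty$. This has two consequences.

First, let $R_\omega$ be the complete ultraproduct of the rings $R^\square_{Q_N}$. It is a graded quotient of $R_\infty$ and an $S_\infty$-algebra. It carries a representation $\rho$ of $\Gamma=\prod_NG_F$. The ring $R_{\omega,0}$, and so $A_\infty$, surjects onto the image of $\T_\infty$ in $\End M_\infty$.

Second, let $\wt F$ be the Galois closure of $F$. For $\tau:F\to\overline\Q$ let $\rho^\tau$ be the corresponding conjugate of $\rho$, restricted to $\Gamma'=\prod_NG_{\wt F}$. The congruence relation (\cite{Wed}; see \cite[\S5.6]{DHKZ} for the form used here) says the following. For a suitable CM type $\Phi$, and after a Tate twist, Frobenius elements at almost all totally split primes act on $H^d(C_{Q_N})$ as roots of their characteristic polynomials on $\bigotimes_{\tau\in\Phi}\bigwedge^n\rho^\tau$. By density and the preceding paragraph, this holds for every element of $\Gamma'$ acting on $M_\infty$.

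The support of $M_\infty$ is a union of components of $\mathrm{Spec}\,A_\infty$, by torsion-freeness and the equality of dimensions. Its fibre at the augmentation of $S_\infty[1/l]$ is $H^d(C_\emptyset)[1/l]$. So the support contains $V(\p)$, by Proposition~\ref{prop:exist}. Let $\eta\subset A_\infty$ be generated by $\p$ and the products $b_ib_j'$. Then
\[A_\infty/\eta=(R_S/\p)[[x,Z,Z']],\]
so $\eta$ is a prime of height $2h-1$ and residue characteristic zero. We also view it as a prime of $\T_\infty$.

\begin{prop}\label{prop:support}
The prime $\eta$ lies in the support of $H^*(C_{\partial,\infty})$.
\end{prop}
\begin{proof}
Suppose not. Then $C_{c,\infty}$ and $C_\infty$ agree at $\eta$. Their Tor-amplitudes over $S_\infty$ are $\le d$ and $\geq d$. So $M=M_{\infty,\eta}$ is a non-zero maximal Cohen--Macaulay module over $A=A_{\infty,\eta}$. The ring $A$ is a domain, since $R_S$ is reduced. If $\mathcal U$ is its punctured spectrum, then
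\begin{equation}\label{eq:CM}
H^0(\mathcal U,M)=M,\qquad H^i(\mathcal U,M)=0\quad(1\le i\le2h-3).
\end{equation}

\emph{Step 1: a line bundle.} The kernel of $R_\infty/\p\to R_\omega/\p$ is a graded ideal in a domain, and it vanishes in degree zero. So it is zero. Let $\mathcal B$ and $\mathcal B'$ be the parts of degree $1$ and $-1$ of $R_\infty/\p$. By rigidity, the algebra generated by $\rho(\Gamma)$ over $A_\infty/\p$ is
\[\mathcal E=\begin{pmatrix}M_n(A_\infty/\p)&M_n(\mathcal B)\\M_n(\mathcal B')&M_n(A_\infty/\p)\end{pmatrix}.\]
We have $\mathcal B\mathcal B'=\eta/\p$. So $\mathcal B$ and $\mathcal B'$ define inverse line bundles on $\mathcal U$. Each is generated by $h$ sections, because $Z$ and $Z'$ have full rank modulo $\eta$. The group $\Gamma$ acts on $\mathcal V=\mathcal B^{\oplus n}\oplus\cO_{\mathcal U}^{\oplus n}$, irreducibly on each fibre.

\emph{Step 2: at each $\mathfrak x\in\mathcal U$, the image of $\Gamma'$ under $(\rho^\tau)_{\tau\in\Phi}$ is Zariski dense in $\prod_\Phi\GL_{2n}$.} The ring $A_\infty/\eta$ is finite over $S_\infty$, of dimension $\dim S_\infty-(2h-1)$. So at most $2h-1$ of the $1+y_i$ are roots of unity in it. Choose a subset as in Proposition~\ref{prop:pres}(2) which avoids them.

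An inertia generator at one of its primes $\tu$ acts by $1+y_ie_i$, where $e_i\in\mathcal E$ is an idempotent lifting $\diag(e_{\sigma,\alpha},0)$. Inertia at $\tu^c$ gives a similar idempotent in the second block. Our primes have degree one and distinct residue characteristics. So a suitable conjugate of the inertia element acts in this way through any chosen $\rho^\tau$, and trivially through the others. It is therefore enough to show that the Lie algebra $\mathfrak n$ generated by the $\Gamma$-conjugates of these idempotents is all of $\End(\mathcal V_{\mathfrak x})$.

Let $\Lambda=A_\infty/\mathfrak x$, and let $\mathcal E_{\mathfrak x}$ be the image of $\mathcal E$ in $\End(\mathcal V_{\mathfrak x})$. Then $\mathfrak n\cap\mathcal E_{\mathfrak x}$ surjects onto $M_n(k)\times M_n(k)$. Choose $X$ in it whose reduction has distinct eigenvalues in $k$. By Hensel's lemma $\Lambda[X]\cong\Lambda^{2n}$, and the projection $\mathcal E_{\mathfrak x}\to\Lambda[X]$ is a polynomial in $\ad X$ over $\Lambda$. Nakayama's lemma gives $\Lambda[X]\subset\mathfrak n$. So $\mathfrak n$ is a sum of root spaces, and it contains a subalgebra $\mathfrak{gl}_n\times\mathfrak{gl}_n$ lifting the two blocks. It is normalized by the irreducible group $\rho(\Gamma)$, so it is not a proper parabolic. If it were $\mathfrak{gl}_n\times\mathfrak{gl}_n$, then $\Gamma$ would permute its two central idempotents. It fixes their reductions, so it would fix them, contrary to irreducibility.

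\emph{Step 3: the Galois module $M$.} Let $\mathcal W=\bigotimes_\Phi\bigwedge^n\mathcal V$, with its action of $\Gamma'$. We claim that at the generic point of $\mathcal U$, the module $M$ is a direct sum of copies of $\mathcal W$. Let $\mathcal H$ be the Zariski closure of $\Gamma'$ in $\GL(\mathcal W)\times\GL(M)$. The congruence relation holds on $\mathcal H$. So the kernel $\mathcal H_1$ of the first projection is unipotent, and the weights on $M$ of a maximal torus are weights of $\mathcal W$.

Let $t$ be a general element of this torus and let $u\in\mathcal H_1$ commute with it. Then $tu$ has separable characteristic polynomial on $\mathcal W$, so it is semisimple on $M$, and $u=1$. Thus $\mathrm{Lie}\,\mathcal H_1\subset\End(M)$ has no zero weight. But its weights lie in the root lattice of a Levi subgroup, so $\mathcal H_1=1$. As $\mathcal W$ is minuscule, the claim follows.

By Step 2, $\cO_{\mathcal U}[\Gamma']$ surjects onto $\mathcal{E}nd(\mathcal W)$. The kernel kills $M$, by the claim and torsion-freeness. Morita equivalence gives $M|_{\mathcal U}\cong\mathcal W\otimes\mathcal N$ for a non-zero coherent sheaf $\mathcal N$. As a vector bundle, $\mathcal W$ has the summand $\mathcal B^{\otimes j}$ for every $0\le j\le nf=2h$. So each $\mathcal N_j=\mathcal N\otimes\mathcal B^{\otimes j}$ in this range is a direct summand of $M|_{\mathcal U}$.

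\emph{Step 4: the contradiction.} The $h$ generators of $\mathcal B$ and the $h$ generators of $\mathcal B'$ give exact Koszul complexes
\[0\to\mathcal N_0\to\dots\to\mathcal N_{h-1}^{\oplus h}\to\mathcal N_h\to0,\qquad0\to\mathcal N_{2h-1}\to\dots\to\mathcal N_h^{\oplus h}\to\mathcal N_{h-1}\to0.\]
Since $h-1\le2h-3$, \eqref{eq:CM} shows that the last map in each complex is surjective on global sections. Hence
\[H^0(\mathcal U,\mathcal N_h)=\mathcal B\mathcal B'\,H^0(\mathcal U,\mathcal N_h)=\eta\,H^0(\mathcal U,\mathcal N_h).\]
This module is a non-zero direct summand of $M$, contradicting Nakayama's lemma.
\end{proof}

\section{Local--global compatibility}

\begin{theorem}\label{thm:direct}
Let $(\pi,\iota)$ be admissible and let $m\geq1$. Suppose that for each $w$ above $\Sigma$, the representation $r|_{G_{F_w}}\bmod\lambda^m$ has a unipotently ramified lift to $\cO$ of type $\le\nu_w$. Then $\pi$ occurs modulo $\lambda^m$ at level $K(\nu)$.
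\end{theorem}
\begin{proof}
It suffices to treat the Hecke operators at an arbitrary finite set $T=T^c$ of good places. Choose $\chi$ by Lemma~\ref{lem:chi} for this $T$, with $|\Omega|=f/2$. By Lemma~\ref{lem:local}(3), we may choose $\p$ so that its components contain the given local lifts.

For large $N$, the twisting set in $Q_N$ provides $\chi_m$. The representation
\[\rho_m=r\chi_m\oplus(r\chi_m)^{c,\vee}\epsilon^{1-2n}\bmod\lambda^m\]
defines a map $R_\infty\to R^\square_{Q_N}\to\cO/\lambda^m$ which kills $b$ and $b'$. Along the ultrafilter, this map is independent of $N$. With suitable frames, its restriction to $R_S$ lifts to a map $R_S/\p\to\cO$, given by twists of our local lifts. Since $A_\infty/\eta$ is a power series ring over $R_S/\p$, the whole map lifts to $y:A_\infty/\eta\to\cO$.

Put $C_y=C_{\partial,\infty}\otimes_{S_\infty,y}\cO$. By Proposition~\ref{prop:support} and Nakayama's lemma, the eigensystem $y$ occurs in $H^*(C_y)[1/l]$. Choose a primitive eigenvector in $H^*(C_y)$ modulo torsion. It shows that $y\bmod\lambda^m$ vanishes on the annihilator of $H^*(C_y/\lambda^m)$.

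Modulo $\lambda^m$, the diamond operators act through $\chi_m$ at the twisting set, and trivially at the other primes of $Q_N$. By \S\ref{ss:unitary}(a), Lemma~\ref{lem:boundary}(1) and \eqref{eq:twist}, $H^*(C_y/\lambda^m)$ is a sum of two copies of $H=H^*(X_{K(\nu)},V_\xi/\lambda^m)_{\rbar}$. Here the operators of $\wt\T$ at $T$ act through the twisted Satake map. So the eigenvalues of $\rho_m$ define a homomorphism on the local ring that these operators generate in $\End H$.

At $w\in T$, the Hecke polynomial of $G$ is the product of two twisted Hecke polynomials of $\GL_n$. These are residually coprime by Lemma~\ref{lem:chi}(3). By Hensel's lemma the operators $T_{w,i}$ lie in this local ring, and the homomorphism sends them to $\theta_\pi(T_{w,i})$.
\end{proof}

\begin{theorem}\label{thm:converse}
Let $(\pi,\iota)$ be admissible, let $v$ lie above $\Sigma$, and suppose that $K_v$ is maximal. If $\pi$ occurs modulo $\lambda^m$ at level $K$, then $r\bmod\lambda^m$ is unramified at $v$.
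\end{theorem}
\begin{proof}
Take $v$ as one of the places $\tu$, and fix $\chi|_{I_v}$. Choose $\sigma\in I_v$ of order prime to $l$ with $a=[\chi](\sigma)\neq1$, and put $t=t_v$. Let $\T_j$ be the image of $\T$ in $\End H^j(\overline X_K,V_\xi/\lambda^m)_{\rbar}$, for $0\le j\le(n^2-1)f$.

Since $f>n^2$, for each $j$ there is a non-empty proper $\Omega$ with $f-|\Omega|=\lfloor j/n^2\rfloor+1$, and Proposition~\ref{prop:cusp} applies to it. Each $\Pi$ contributing to $H^d(C_Q)$ satisfies $(\rho_\Pi(\sigma)-1)(\rho_\Pi(t)-1)=0$, because $K_v$ is maximal. Taking traces, we obtain a continuous function $\mathcal T:G_F\to\T_j$ with
\begin{gather*}
\mathcal T(g\sigma t)-\mathcal T(g\sigma)-\mathcal T(gt)+\mathcal T(g)=0,\\
\mathcal T(\Frob_w)=\chi_m(\Frob_w)T_{w,1}+\chi_m^c(\Frob_w)^{-1}T'_w.
\end{gather*}
The second formula holds for almost all good $w$, and $T_w'\in\T$ does not depend on $\chi$.

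For each $j$, do this for two characters $\chi'$ and $\chi$, choosing the prime $s$ for $\chi$ to be large and prime to the order of $\chi'$. By Lemma~\ref{lem:chi}(4), each coset of $\ker r$ contains an element $g$ with $\chi\chi^c(g)\neq\chi'\chi'^c(g)$ for all $j$. Choose good places $w_1,\dots,w_4$ whose Frobenius elements approximate $g\sigma t$, $g\sigma$, $gt$ and $g$ closely enough. Put
\[Y=a(T_{w_1,1}-T_{w_2,1})-(T_{w_3,1}-T_{w_4,1}),\qquad Y'=T'_{w_1}-T'_{w_2}-T'_{w_3}+T'_{w_4}.\]
In $\T_j$ we have $\chi_m(g)Y+\chi_m^c(g)^{-1}Y'=0$, and the same equation holds for $\chi'_m$. This system has unit determinant, so $Y=0$ in every $\T_j$. By \eqref{eq:LH}, $\theta_\pi(Y)\equiv0\bmod\lambda^m$. This says that
\[(a-1)\tr\bigl(r(g)(r(t)-1)\bigr)\equiv0\bmod\lambda^m.\]
The element $a-1$ is a unit and the $r(g)$ span $M_n(\cO)$. So $r(t)\equiv1\bmod\lambda^m$.
\end{proof}

\begin{lemma}\label{lem:finite}
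Suppose that $\pi^K=0$. For each admissible $\iota$, $\pi$ occurs modulo $\lambda^m$ at level $K$ for only finitely many $m$. For all but finitely many $l$, it does not occur modulo $\lambda$.
\end{lemma}
\begin{proof}
By Franke's theorem, an eigensystem in the complex cohomology of $X_K$ comes from an isobaric sum of regular algebraic cuspidal representations, up to twists, and so has a Galois representation. If it agrees with $\theta_\pi$ at the good places, then it does so almost everywhere. By Jacquet--Shalika it then comes from $\pi$ itself; compare \cite[Theorem 2.4.10]{ACC}. This is excluded, as $\pi^K=0$.

So there is a Hecke operator $t$, with algebraic integer coefficients, which kills the rational cohomology and has $\theta_\pi(t)\neq0$. After inverting the orders of the stabilizers, the integral cohomology is finitely generated. Multiplying $t$ by an integer, we may assume that it kills the integral cohomology. Then $t^2$ kills the cohomology modulo any $\lambda^m$, provided that $t$ involves no place above $l$. An occurrence modulo $\lambda^m$ therefore forces $\lambda^m\mid\theta_\pi(t)^2$. One choice of $t$ serves for almost all $l$, and any given $l$ can be avoided.
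\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
If $r\bmod\lambda^m$ is unramified at $v$, apply Theorem~\ref{thm:direct} with an unramified lift at $v$, and with $r|_{G_{F_w}}$ at the other places. The converse is Theorem~\ref{thm:converse}, and the finiteness is Lemma~\ref{lem:finite}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
As in \cite[\S6.5]{ACC}, choose $n^2$ linearly disjoint solvable CM extensions $F_i/F$ satisfying Definition~\ref{def:adm}(1). We require that the base change of $\pi$ be cuspidal, and that it have Iwahori-fixed vectors and $q_w>n+1$ at each ramified place $w$. Let $l$ be large and let $\rbar$ be irreducible. The spaces $(\ad^0\rbar)^{G_{F_i}}$ are linearly independent, so one of them vanishes. Thus $\rbar$ stays irreducible over some $F_i$.

Over $F_i$, fix a totally split prime $p$ above which $\pi$ is unramified. By genericity no ratio of Satake parameters above $p$ equals $p$, and this remains true modulo almost every $\lambda$. So the base change to $F_i$ is admissible for large $l$. Types are unchanged by a base change of degree prime to $l$.

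Let $\nu_w$ be the type of $\rbar(t_w)$. The minimally ramified lifts of \cite[\S2.4.4]{CHT} have type $\nu_w$. By Theorem~\ref{thm:direct}, the base change of $\pi$ occurs modulo $\lambda$ at level $K(\nu)$. There are finitely many possibilities for $i$ and $\nu$. For large $l$, Lemmas~\ref{lem:finite} and~\ref{lem:local}(1) therefore give the last inequality in
\[\mathrm{type}\,\rbar(t_v)\le\mathrm{type}\,r|_{G_{F_v}}\le\mathrm{type}\,\pi_v\le\mathrm{type}\,\rbar(t_v).\]
The first inequality holds because ranks can only drop on reduction. The second follows from \cite{Var} and Lemma~\ref{lem:local}(2). So all are equalities, and the same lemma gives (1).

Swan conductors, and invariants under the prime-to-$l$ part of inertia, are preserved by reduction. The rank of $r(t_v)-1$ is preserved too, so it is preserved on each direct summand. Hence $r$ and $\rbar$ have the same conductor at $v$. This proves (2).

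It remains to prove irreducibility for large $l$ in the two special cases. If $\pi_v$ is supercuspidal, then $r|_{G_{F_v}}$ is a twist of an irreducible representation of a fixed finite group. It stays irreducible modulo large $l$.

Let $n=2$, and suppose that $\rbar$ is reducible for infinitely many $l$. Its characters have bounded conductor away from $l$, by \cite{Var}. They have bounded exponents on inertia above $l$, by \cite{AHTW} and Fontaine--Laffaille theory. By Serre's argument \cite[\S3.6]{Ser}, there are two algebraic Hecke characters whose reductions are the constituents of $\rbar$ for infinitely many $l$. Their isobaric sum then has the same Hecke eigenvalues as $\pi$ almost everywhere, which contradicts cuspidality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
This is the case $n=2$ of Theorem~\ref{thm:B}.
\end{proof}

\end{document}
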